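\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\allowdisplaybreaks
\begin{document}

\title{Uniqueness of weak solutions with bounded density for a viscous compressible fluid and a rigid body in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In two dimensions, weak solutions of the incompressible Navier--Stokes equations are unique, even when a rigid body moves in the fluid. For compressible fluids, the known uniqueness results require more than finite energy and bounded density. We prove that these two properties suffice. Weak solutions with bounded density of the 2D ``viscous compressible fluid + rigid body'' system are unique up to collision, are continuous in time, and satisfy the energy equality. The pressure law is any $C^1$ function, the density may jump and vanish, and the initial velocity only has finite kinetic energy. The same holds for a fluid alone, in a bounded domain or on the torus.
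\end{abstract}

\section*{Introduction}

We consider a rigid body moving in a viscous barotropic fluid which fills the rest of a bounded planar domain. When the fluid is incompressible, finite energy determines the motion until the body reaches the wall. This was proved by Glass and Sueur \cite{GS} for no-slip conditions and by Bravin \cite{Bra} for Navier conditions. When the fluid is compressible, weak solutions of finite energy were constructed by Lions \cite{Lions}, and in the presence of bodies in \cite{DE,Fei}. It is natural to ask whether those with bounded density are unique. This bound is what keeps regular planar flows regular \cite{Des}, and it allows the discontinuous solutions of Hoff \cite{Hoff95}.

Even for a fluid alone, the available answers need more regularity. The weak-strong uniqueness theorems of \cite{Ger,FJN}, and of \cite{KNP} for a fluid with a body, compare a weak solution with one whose velocity is Lipschitz. For discontinuous densities, Hoff \cite{Hoff06} treated linear pressure laws. Danchin, Fanelli and Paicu \cite{DFP} treated general laws when the density has striated regularity. Danchin and Mucha \cite{DM} constructed solutions on the torus with bounded density and $H^1$ initial velocity. They proved uniqueness for a linear pressure and conjectured it for nonlinear ones. Recently Pescatore and Violini \cite{PV} proved uniqueness in the regularity class of \cite{DM} for all $C^1$ pressure laws.

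Here we show that no regularity assumption is needed. Weak solutions with bounded density satisfy the energy equality (Theorem \ref{ene}) and are unique (Theorem \ref{uni}). Compared with \cite{PV}, the initial velocity is lowered from $H^1$ to the scaling-critical energy space, neither solution is assumed to have more than the energy regularity, and no-slip walls and a moving body are allowed. We also determine, on the torus and away from vacuum, exactly which $L^2$ velocities produce such a solution (Theorem \ref{exi}).

The strategy comes from \cite{Bra} and \cite{GS}. One solution is carried into the geometry of the other by a map $\varphi=X_2\circ X_1^{-1}$. The resulting errors contain the factor $\nabla\varphi-I$, which vanishes at $t=0$ and can therefore be paired with estimates weighted in time. Those estimates are obtained by identifying the weak solution with the strong solution of a linear problem.

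In \cite{Bra,GS} the maps $X_i$ are smooth extensions of the rigid motions. We use the flows of the two velocities instead, so that $\varphi$ matches the two mass distributions as well as the two bodies. Comparing compressible flows particle by particle goes back to \cite{Hoff06,DFP}. The new difficulty is that our flows need not be Lipschitz. We measure $\nabla\varphi-I$ in $L^2$, in the Eulerian frame of the first solution, where the viscous term is still coercive. We then add its squared norm to the energy of the difference with the weight $t^{-1}+p$, and let $p\to\infty$ as in Yudovich's argument \cite{Yud}.

Several other ingredients are borrowed. Testing with the material derivative is due to Hoff \cite{Hoff95}. Hao, Shao, Wei and Zhang \cite{HSWZ} used it at the $L^2$ level for inhomogeneous incompressible fluids. The splitting in Lemma \ref{ell} is that of \cite{SWZ}. For Sobolev flows of fields with exponentially integrable gradient, see \cite{ANS}. For the energy equality under additional assumptions on the density or the velocity, see \cite{NNT,YWW}.

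\section{Setting}

\subsection{The ``viscous compressible fluid + rigid body'' system}

Let $\Omega\subset\R^2$ be a smooth bounded domain and let $\cS_0\subset\Omega$ be the closure of a smooth simply connected domain. At time $t$ the body occupies $\cS(t)=h(t)+Q(t)\cS_0$, where $Q(t)$ is the rotation of angle $\theta(t)$. The fluid occupies $\cF(t)=\Omega\setminus\cS(t)$. With $r=\theta'$ and $x^\perp=(-x_2,x_1)$, the velocity of the body is $u_\cS=h'+r(x-h)^\perp$. The equations are
\begin{equation}\label{sys}
\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\qquad \partial_t(\rho u)+\div(\rho u\otimes u)=\div\Sigma\qquad\text{in }\cF(t),\\
&u=0\ \text{ on }\partial\Omega,\qquad u=u_\cS\ \text{ on }\partial\cS(t),\\
&mh''=-\int_{\partial\cS(t)}\Sigma n,\qquad \mathcal Jr'=-\int_{\partial\cS(t)}(x-h)^\perp\cdot\Sigma n,
\end{aligned}
\end{equation}
where $n$ points out of the fluid, $(\nabla u)_{ij}=\partial_ju_i$, and
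\[
\Sigma=\bS(\nabla u)-P(\rho)I,\qquad \bS(G)=\mu(G+G^T)+\lambda(\tr G)I .
\]
We assume $\mu>0$, $\nu:=2\mu+\lambda>0$ and $P\in C^1([0,\infty))$, normalized by $P(0)=0$. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and use the Frobenius norm for matrices. With $\alpha=\min(\mu,\nu)$,
\begin{equation}\label{coer}
\int_\Omega\bS(\nabla\psi):\nabla\psi=\mu\|\nabla\psi\|_2^2+(\mu+\lambda)\|\div\psi\|_2^2\geq\alpha\|\nabla\psi\|_2^2,\qquad\psi\in H^1_0(\Omega).
\end{equation}

On $\cS(t)$ we let $\rho$ and $u$ denote the density and the velocity of the body. Both are extended by zero outside $\Omega$. A field of the form $\ell+\omega x^\perp$ is called rigid. The initial data satisfy
\[
0\leq\rho_0\in L^\infty(\Omega),\qquad \sqrt{\rho_0}\,u_0\in L^2(\Omega),\qquad u_0\text{ is rigid on }\cS_0,\qquad m=\int_{\cS_0}\rho_0>0 .
\]
We place the origin at the initial centre of mass of the body, so that $\int_{\cS_0}\rho_0y\,dy=0$ and $\mathcal J=\int_{\cS_0}\rho_0|y|^2dy$.

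We also consider a \emph{fluid alone}. In that case $\cS_0=\emptyset$, $\rho_0\not\equiv0$, and $\Omega$ is either as above or the torus $\T^2$.

\subsection{Definition of weak solutions}

Given the motion of the body, set
\begin{align*}
V(t)&=\{\psi\in H^1_0(\Omega;\R^2):\ \psi\text{ is rigid on }\cS(t)\},\\
\mathcal T&=\{\psi\in C_c^\infty([0,T)\times\Omega;\R^2):\ \nabla\psi+\nabla\psi^T=0\text{ near }\{(t,x):x\in\cS(t)\}\}.
\end{align*}

\begin{Definition}\label{def}
A weak solution with bounded density on $[0,T]$ is a triple $(\cS,\rho,u)$ such that:
\begin{itemize}
\item $h$ and $\theta$ are Lipschitz and vanish at $t=0$, and $\cS(t)\subset\Omega$ for all $t\in[0,T]$;
\item $0\leq\rho\in L^\infty((0,T)\times\Omega)$, $\sqrt\rho\,u\in L^\infty(0,T;L^2)$, $u\in L^2(0,T;H^1_0)$, and $u=u_\cS$ on $\cS(t)$ for a.e.\ $t$;
\item for every $\psi\in C_c^\infty([0,T)\times\R^2)$,
\begin{equation}\label{mass}
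\int_0^T\!\!\int_\Omega\rho\,(\partial_t\psi+u\cdot\nabla\psi)=-\int_\Omega\rho_0\psi(0);
\end{equation}
\item for every $\psi\in\mathcal T$,
\begin{equation}\label{mom}
\int_0^T\!\!\int_\Omega\rho u\cdot(\partial_t\psi+u\cdot\nabla\psi)-\Sigma:\nabla\psi=-\int_\Omega\rho_0u_0\cdot\psi(0).
\end{equation}
\end{itemize}
\end{Definition}

Since $\Sigma$ is symmetric, its values in the body play no role in \eqref{mom}. No energy inequality is required.

\subsection{An existence result}

The density of the solutions of \cite{Lions,DE,Fei} is not known to be bounded in general. Strong solutions satisfy Definition \ref{def}, and so do the solutions of \cite{Des,DM}, which have $u_0\in H^1$. The following theorem shows that the class reaches the energy space. It is proved in the appendix.

\begin{Theorem}\label{exi}
Consider a fluid alone on $\T^2$, with $P(\rho)=\rho^\gamma$, $\gamma>1$ and $\mu+\lambda\geq0$. Let $\rho_0,1/\rho_0\in L^\infty$ and $u_0\in L^2$. A weak solution with $\rho$ and $1/\rho$ bounded exists on some interval $[0,T]$ if and only if
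\[
\Delta^{-1}\div(\rho_0u_0)\in L^\infty(\T^2).
\]
\end{Theorem}

The condition places no restriction on the divergence-free part of the momentum.

\section{Main results}

Both results hold for system \eqref{sys} and for a fluid alone. Let $H(\rho)=\rho\int_1^\rho P(z)z^{-2}dz$, with $H(0)=0$.

\begin{Theorem}\label{ene}
Every weak solution with bounded density satisfies
\[
\rho\in C([0,T];L^q(\Omega))\quad(1\leq q<\infty),\qquad\sqrt\rho\,u\in C([0,T];L^2(\Omega)),
\]
and, for every $t\in[0,T]$,
\[
\frac12\int_\Omega\rho|u|^2(t)+\int_{\cF(t)}H(\rho(t))+\int_0^t\!\!\int_\Omega\bS(\nabla u):\nabla u=\frac12\int_\Omega\rho_0|u_0|^2+\int_{\cF(0)}H(\rho_0).
\]
\end{Theorem}

\begin{Theorem}\label{uni}
Two weak solutions with bounded density on $[0,T]$ which have the same initial data coincide.
\end{Theorem}

The velocities coincide in the vacuum region too. We make no claim about solutions with unbounded density, or about the motion after a collision.

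The proofs are written for system \eqref{sys}. Section \ref{alone} lists the changes for a fluid alone.

\section{Regularity in time}\label{sreg}

Fix a weak solution with bounded density, and set $M=\|\rho\|_{L^\infty}$ and $N(t)=1+\|\nabla u(t)\|_2$. The first lemma provides an acceleration field. Its proof is deferred to Section \ref{preg}.

\begin{Lemma}\label{reg}
There is a field $a$, with $\sqrt\rho\,a\in L^2(s,T;L^2)$ for all $s>0$, such that:
\begin{itemize}
\item[(i)] $\partial_t(\rho u)+\div(\rho u\otimes u)=\rho a$ in $\mathcal D'((0,T)\times\Omega)$;
\item[(ii)] for a.e.\ $t$ and all $\psi\in V(t)$, $\ \int_\Omega\rho a\cdot\psi+\Sigma:\nabla\psi=0$;
\item[(iii)] $\|N\|^2_{L^\infty(s,T)}+\int_s^T\|\sqrt\rho\,a\|_2^2\leq CN(s)^2$ for a.e.\ $s$, and for $s=0$ if $u_0\in V(0)$;
\item[(iv)] $\int_\Omega\rho|u|^2(t)\leq\int_\Omega\rho_0|u_0|^2+Ct$ for a.e.\ $t$.
\end{itemize}
The constant depends on the solution only through upper bounds for $T$, $M$, $\|r\|_{L^\infty}$, $\|u\|_{L^2H^1}$ and $1/\dist(\cS(t),\partial\Omega)$.
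\end{Lemma}

The second lemma turns (ii) into a bound for the gradient.

\begin{Lemma}\label{ell}
Let $t\in[0,T]$, $f\in L^2(\Omega)$, $\Pi\in L^\infty(\Omega)$ and $v\in V(t)$. Assume that
\[
\int_\Omega f\cdot\psi+(\bS(\nabla v)-\Pi I):\nabla\psi=0\qquad\text{for all }\psi\in V(t).
\]
Set $N_v=\|\nabla v\|_2+\|\Pi\|_\infty$. Then, with $C$ independent of $t$ and of $q\in[2,\infty)$,
\[
\|\nabla v\|_q\leq Cq\|\Pi\|_\infty+C\sqrt q\,N_v^{2/q}(N_v+\|f\|_2)^{1-2/q}.
\]
\end{Lemma}

\begin{proof}
The coefficients of the rigid field $v|_{\cS(t)}$ are bounded by $C\|\nabla v\|_2$, so it suffices to work in $\cF(t)$. Let $z\in H^1_0(\cF(t))$ solve $\div\bS(\nabla z)=\nabla\Pi$. For this Dirichlet problem in a smooth bounded domain,
\[
\|\nabla z\|_{L^2}+\|\nabla z\|_{BMO}\leq C\|\Pi\|_\infty ,
\]
see \cite{Acq} and its use in \cite{SWZ}. By the John--Nirenberg inequality, $\|\nabla z\|_{L^q}\leq Cq\|\Pi\|_\infty$.

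The field $w=v-z$ solves $\div\bS(\nabla w)=f$ with rigid boundary values. Hence $\|\nabla w\|_{L^2}\leq CN_v$ and $\|w\|_{H^2}\leq C(N_v+\|f\|_2)$. We apply to $g=\nabla w$ the planar inequality
\[
\|g\|_{L^q}\leq C\sqrt q\,\|g\|_{L^2}^{2/q}\|g\|_{H^1}^{1-2/q}.
\]
The constants are uniform in $t$, because $\partial\cF(t)$ consists of rigid copies of fixed curves which stay a positive distance apart.
\end{proof}

Define
\[
c(t)=t^{-1/2}N(t)+\|\sqrt\rho\,a(t)\|_2,\qquad\eta(t)=\Big(\int_0^tN^2\Big)^{1/2}\geq t^{1/2}.
\]
Integrating (iii) over $s\in(0,t)$ gives, for a.e.\ $t$,
\begin{equation}\label{weight}
tN(t)^2+\int_0^ts\,c(s)^2ds\leq C\eta(t)^2 .
\end{equation}
Since $N^{2/q}=t^{1/q}(t^{-1/2}N)^{2/q}$, Lemma \ref{ell} and (ii) give
\begin{equation}\label{grad}
\|\nabla u(t)\|_q\leq C\big(q+\sqrt q\,t^{1/q}c(t)\big),\qquad2\leq q<\infty .
\end{equation}
In particular $u\in L^1(0,T;W^{1,q})$ for every finite $q$.

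For a.e.\ $s$, the restriction of the solution to $[s,T]$ is a weak solution with data $(\cS(s),\rho(s),u(s))$. For this restriction \eqref{weight} and \eqref{grad} hold with the same constants. The quantity $\eta(t)^2$ becomes $\int_s^{s+t}N^2$, which tends to $0$ with $t$, uniformly in $s$. It therefore suffices to prove Theorems \ref{ene} and \ref{uni} on an interval $[0,\tau]$, $\tau\leq\min(1,T)$, such that $\eta(\tau)$ is below a constant which does not depend on the starting time. Finitely many overlapping intervals of this kind cover $[0,T]$.

\section{The change of variables}

\begin{Lemma}\label{flow}
If $\eta(\tau)$ is small enough, there are homeomorphisms $X(t)$ of $\overline\Omega$, $0\leq t\leq\tau$, with inverses $Y(t)$, such that
\[
X(t,y)=y+\int_0^tu(s,X(s,y))\,ds .
\]
Moreover $X(t,y)=y$ on $\partial\Omega$ and $X(t,y)=h(t)+Q(t)y$ on $\cS_0$. The maps $X(t)$ and $Y(t)$ are bounded in $W^{1,18}(\Omega)$. The matrix $A=\nabla X$ has determinant $J>0$ a.e., and
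\begin{equation}\label{small}
\int_\Omega\big(|A-I|+|A^{-1}-I|\big)^k\,dy\leq C\,t\,\eta(t)^2,\qquad2\leq k\leq16 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $u^\varepsilon$ be the mollification of $u$ in space by a radial kernel. Let $X^\varepsilon$ be its flow in $\R^2$, and define $Y^\varepsilon,A^\varepsilon,J^\varepsilon$ accordingly. With $K(t,y)=\int_0^t|\nabla u^\varepsilon|(s,X^\varepsilon(s,y))\,ds$, Gr\"onwall's lemma gives
\[
|(A^\varepsilon)^{\pm1}-I|\leq e^K-1,\qquad (J^\varepsilon)^{\pm1}\leq e^{2K}.
\]
Set $L(t)=\int(e^{20K}-1-20K)\,dy$. This function is continuous. For fixed $\varepsilon$ it is $o(t)$ at $0$, because $K^2\leq t\int_0^t\|\nabla u^\varepsilon\|_{L^\infty}^2$.

Suppose that $L(s)\leq s$ for $s\leq t$. Where $J^\varepsilon<1/2$ we have $K>\frac12\log2$, so
\[
\int_{\{J^\varepsilon(s)<1/2\}}\frac{dy}{J^\varepsilon}\leq CL(s)\leq Cs .
\]
We use the Cauchy--Schwarz inequality on this set and change variables. For $q\geq2$ this gives
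\[
\int|\nabla u^\varepsilon(s,X^\varepsilon)|^q\,dy\leq2\|\nabla u(s)\|_q^q+(Cs)^{1/2}\|\nabla u(s)\|_{2q}^q .
\]
By \eqref{grad}, \eqref{weight} and the identity $\int_0^ts^{2/q-1}ds=\frac q2t^{2/q}$,
\[
\|K(t)\|_{L^q}\leq C\int_0^t\big(q+\sqrt q\,s^{1/q}c(s)\big)ds\leq Cq\,t^{1/q}\eta(t).
\]
Expanding the exponential and using $q^q\leq e^qq!$, we get, for $\eta(\tau)$ small,
\[
L(t)\leq t\sum_{q\geq2}(C\eta(t))^q\leq Ct\eta(t)^2\leq t/2 .
\]
By continuity this bound holds on all of $[0,\tau]$. Hence, for $2\leq k\leq18$,
\begin{equation}\label{smalleps}
\int|\nabla X^\varepsilon-I|^kdy+\int|\nabla Y^\varepsilon-I|^kdx\leq2\int(e^K-1)^ke^{2K}dy\leq Ct\eta(t)^2 .
\end{equation}

Thus $X^\varepsilon(t)$ and $Y^\varepsilon(t)$ are uniformly H\"older continuous. Also $|\partial_tX^\varepsilon|\leq\|u(t)\|_\infty$, which is integrable. Along a subsequence, $X^\varepsilon$ and $Y^\varepsilon$ converge uniformly to mutually inverse maps $X$ and $Y$, which satisfy the bound \eqref{smalleps}. Since $u^\varepsilon\to u$ in $L^1L^\infty$, the map $X$ solves the integral equation.

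We have $u^\varepsilon=0$ at distance greater than $\varepsilon$ from $\Omega$, and $u^\varepsilon=u_\cS$ at depth greater than $\varepsilon$ in the body. This identifies $X$ outside $\Omega$ and on $\cS_0$.

Planar homeomorphisms of class $W^{1,k}$, $k>2$, are differentiable a.e., preserve null sets and satisfy the change of variables formula \cite{HK}. So $\nabla Y\circ X=A^{-1}$ a.e. By the weak continuity of determinants $J\geq0$, hence $J>0$. Finally,
\[
\int|A^{-1}-I|^kdy=\int|\nabla Y-I|^k\det\nabla Y\,dx,
\]
and \eqref{small} follows from \eqref{smalleps}.
\end{proof}

A change of variables and the Cauchy--Schwarz inequality give
\begin{equation}\label{comp}
\|g\circ X\|_q+\|g\circ Y\|_q\leq C\|g\|_{2q},\qquad1\leq q<\infty .
\end{equation}
By approximation with smooth functions, composition with $X$ or $Y$ maps $W^{1,32}$ into $W^{1,8}$ and $W^{1,8}$ into $H^1$, and the chain rule holds.

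Put $U=u\circ X$ and $G=\nabla u\circ X$, and denote by a prime the time derivative at fixed $y$. Then $U\in L^1(0,\tau;W^{1,8})$, $G\in L^1(0,\tau;L^q)$ for all finite $q$, and for a.e.\ $y$
\begin{equation}\label{ode}
A'=GA,\qquad J'=J\tr G .
\end{equation}

\begin{Lemma}\label{lag}
We have $(\rho\circ X)J=\rho_0$. As a function with values in $L^2(\rho_0\,dy)$, $U$ is continuous on $[0,\tau]$ and locally $H^1$ on $(0,\tau]$, with $U(0)=u_0$ and $U'=a\circ X$. Moreover $r$ is locally $H^1$ on $(0,\tau]$ and $|r'|\leq Cc$.
\end{Lemma}

\begin{proof}
Let $\kappa\in C_c^\infty([0,\tau))$, $\Psi\in C_c^\infty(\Omega)$ and $\psi^\varepsilon=\kappa(t)\Psi(Y^\varepsilon)$. For small $\varepsilon$ this function is compactly supported in $\Omega$. It is Lipschitz in space and $H^1$ in time, so by density it can be used in \eqref{mass} and, if $\kappa$ vanishes near $0$, in Lemma \ref{reg}(i). By \eqref{smalleps},
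\[
\partial_t\psi^\varepsilon+u\cdot\nabla\psi^\varepsilon=\kappa'\Psi(Y^\varepsilon)+(u-u^\varepsilon)\cdot\nabla\psi^\varepsilon\longrightarrow\kappa'\Psi(Y)\quad\text{in }L^2L^2 .
\]
Passing to the limit and changing variables, we find $(\rho\circ X)J=\rho_0$ and $\partial_t(\rho_0U)=\rho_0\,a\circ X$. In particular $\int\rho_0|U'|^2dy=\|\sqrt\rho\,a\|_2^2$.

On $\cS_0$ we have $U=h'+r(Qy)^\perp$. Therefore
\[
\mathcal Jr=\int_{\cS_0}\rho_0U\cdot(Qy)^\perp,\qquad\mathcal Jr'=\int_{\cS_0}\rho_0U'\cdot(Qy)^\perp,
\]
which gives the bound on $r'$.

Let $\mathcal H$ be the closed subspace of $L^2(\rho_0\,dy)$ of fields which are rigid on $\cS_0$. The fields $\psi_0\in C_c^\infty(\Omega)$ which are rigid near $\cS_0$ are dense in $\mathcal H$. For such a field, \eqref{mom} gives $\int\rho_0U(t)\cdot\psi_0(X(t))\to\int\rho_0u_0\cdot\psi_0$ as $t\to0$. Since $Q^TU$ is bounded in $\mathcal H$ and $Q(t)\to I$, it follows that $U(t)\rightharpoonup u_0$. By Lemma \ref{reg}(iv) the convergence is strong.
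\end{proof}

\section{Proof of Theorem \ref{ene}}

For continuous $\psi$, Lemma \ref{lag} gives
\[
\int\rho\psi\,dx=\int\rho_0\psi(X)\,dy,\qquad\int\sqrt\rho\,u\cdot\psi\,dx=\int\sqrt{\rho_0}\,U\cdot\psi(X)\sqrt J\,dy .
\]
Since $J\in C([0,\tau];L^1)$, both $\rho$ and $\sqrt\rho\,u$ are weakly continuous in $L^2$. Their squared norms are $\int\rho_0^2/J$ and $\int\rho_0|U|^2$. The first is continuous by \eqref{ode} and dominated convergence, because $\rho_0/J\leq M$. The second is continuous by Lemma \ref{lag}. As $\rho$ is bounded, the continuity statements follow.

Taking $\psi=u(t)$ in Lemma \ref{reg}(ii), we get, for a.e.\ $t>0$,
\[
\frac12\frac d{dt}\int\rho_0|U|^2dy=\int\rho a\cdot u\,dx=-\int_\Omega\bS(\nabla u):\nabla u+\int_{\cF(t)}P(\rho)\div u .
\]
On the other hand, \eqref{ode} and $\rho\,\partial_\rho H-H=P$ give
\[
\big(JH(\rho_0/J)\big)'=-P(\rho_0/J)\,J\tr G ,
\]
including where $\rho_0=0$. We integrate this over $\cF(0)$ and add it to the previous identity. The energy equality follows on $[s,t]$ for $s>0$, and on $[0,t]$ by continuity. \qed

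\section{Proof of Theorem \ref{uni}}\label{puni}

Let $(\cS_i,\rho_i,u_i)$, $i=1,2$, be two solutions with the same data. We attach the index $i$ to the objects defined above, and set $c=c_1+c_2$ and $\eta=\eta_1+\eta_2$. Constants may depend on the bounds in Definition \ref{def} for both solutions, but not on $t$ or on the exponent $p$ introduced below.

Every function of $y$ is also regarded as a function of $x=X_1(t,y)$. In this section $\nabla$ is the gradient in $x$, so that $\nabla f=(\nabla_yf)A_1^{-1}$ and $dx=J_1dy$. The map $\varphi=X_2\circ Y_1$ sends $\cS_1(t)$ onto $\cS_2(t)$. Define
\[
\xi=X_2-X_1,\qquad W=U_1-U_2,\qquad B=\nabla\xi=\nabla\varphi-I=A_2A_1^{-1}-I .
\]
By \eqref{ode},
\begin{equation}\label{kin}
\xi'=-W,\qquad\nabla W=G_1-G_2(I+B),\qquad B'=-\nabla W-BG_1 .
\end{equation}

\medskip\noindent\emph{Step 1: test functions.}
The field $W$ need not be rigid on either body. We correct it by setting
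\[
\zeta_1=W+r_2\xi^\perp,\qquad\zeta_2=W+r_1\xi^\perp=\zeta_1+\hat r\xi^\perp,\qquad\hat r=r_1-r_2 .
\]
On $\cS_0$ we have $U_i=h_i'+r_i(X_i-h_i)^\perp$, so $\zeta_i-\hat rX_i^\perp$ is independent of $y$ there. Moreover $\zeta_i$ is $W^{1,8}$ in $y$ and vanishes on $\partial\Omega$. Hence $\zeta_i\circ Y_i\in V_i(t)$ for a.e.\ $t$.

With $g=1+|G_1|+|G_2|$, put
\[
E=\int\rho_0|\zeta_1|^2dy,\quad D=\int|\nabla\zeta_1|^2dx,\quad b=\int|B|^2dx,\quad\Gamma=\int g^2|B|^2dx .
\]
The form of $\zeta_1$ on $\cS_0$ and Poincar\'e's inequality give
\begin{equation}\label{easy}
\mathcal J\hat r^2\leq E\leq C,\qquad\int\rho_0|\xi|^2dy=\int\rho_1|\xi|^2dx\leq Cb .
\end{equation}

Let $\Theta=\sum_i(|A_i-I|+|A_i^{-1}-I|)$. Then $|B|\leq\Theta(1+\Theta)$ and $J_i^{\pm1}\leq C(1+\Theta)^2$. So \eqref{small} implies
\begin{equation}\label{apriori}
b\leq Ct\eta(t)^2,\qquad\int|B|^4J_1^2J_i^{-1}dy\leq Ct\qquad(i=1,2).
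\end{equation}

\medskip\noindent\emph{Step 2: the energy of the difference.}
We apply Lemma \ref{reg}(ii) to solution $i$ with $\psi=\zeta_i\circ Y_i$. Writing $\Sigma_i=\bS(G_i)-P(\rho_0/J_i)I$ and changing variables, we obtain
\begin{gather*}
\int\rho_0U_1'\cdot\zeta_1\,dy+\int\Sigma_1:\nabla\zeta_1\,dx=0,\\
\int\rho_0U_2'\cdot\zeta_2\,dy+\int\Sigma_2\cof(I+B):\nabla\zeta_2\,dx=0 .
\end{gather*}
In two dimensions $\cof(I+B)=I+\cof B$. The densities satisfy $\rho_0/J_1=(\rho_0/J_2)\det(I+B)$, and both are bounded. Therefore
\[
|P(\rho_0/J_1)-P(\rho_0/J_2)|\leq C\min\{1,|\det(I+B)-1|\}\leq C|B| .
\]
By \eqref{kin}, $G_1-G_2=\nabla\zeta_1-r_2\nabla\xi^\perp+G_2B$. Hence
\[
\Sigma_1-\Sigma_2\cof(I+B)=\bS(\nabla\zeta_1)+R,\qquad|R|\leq Cg|B| .
\]
We subtract the two equations and use $\zeta_1'=W'+r_2'\xi^\perp-r_2W^\perp$ and $W^\perp\cdot\zeta_1=r_2\,\xi\cdot\zeta_1$. This gives
\begin{align*}
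\frac12E'+\int\bS(\nabla\zeta_1):\nabla\zeta_1\,dx={}&-\int R:\nabla\zeta_1\,dx+\int\rho_0(r_2'\xi^\perp-r_2^2\xi)\cdot\zeta_1\,dy\\
&+\hat r\int\rho_0U_2'\cdot\xi^\perp dy+\hat r\int\Sigma_2\cof(I+B):\nabla\xi^\perp dx .
\end{align*}
The first term on the right is at most $C\sqrt{\Gamma D}$. The second and the third are at most $Cc\sqrt{bE}$, by Lemma \ref{lag} and \eqref{easy}. The last is at most
\[
C|\hat r|\int g\,(|B|+|B|^2)\,dx\leq C\sqrt{E\Gamma}+C\Gamma .
\]
By \eqref{coer} and Young's inequality,
\begin{equation}\label{Eineq}
E'+\alpha D\leq C(E+\Gamma+c^2b).
\end{equation}

\medskip\noindent\emph{Step 3: the deformation.}
The time derivative of $|B|^2J_1$ is bounded by $Cg(1+\Theta)^6$, which is integrable in $(t,y)$. So $b$ is absolutely continuous, and by \eqref{kin}
\begin{equation}\label{bineq}
b'=\int\big(2B:B'+|B|^2\tr G_1\big)dx\leq2\sqrt{bD}+C\sqrt{b\Gamma}.
\end{equation}

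Let $p\geq2$. By the Cauchy--Schwarz inequality and \eqref{apriori},
\[
\int|G_i|^{2p}|B|^2dx\leq\Big(\int|G_i|^{4p}J_i\,dy\Big)^{1/2}(Ct)^{1/2}=\|\nabla u_i\|_{4p}^{2p}\,(Ct)^{1/2}.
\]
H\"older's inequality for the measure $|B|^2dx$ then gives
\[
\int|G_i|^2|B|^2dx\leq Cb^{1-1/p}\,t^{1/(2p)}\|\nabla u_i\|_{4p}^2 .
\]
Using \eqref{grad} and $b\leq Ct$, we conclude that
\begin{equation}\label{Gineq}
\Gamma+c^2b+p^2b\leq C\,b^{1-1/p}\big(p^2+p\,t^{1/p}c^2\big).
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Set
\[
z=E+\frac\alpha4\,\omega\,b,\qquad\omega(t)=\frac1t+p .
\]
By \eqref{bineq} and Young's inequality,
\[
\frac\alpha4\,\omega\,b'\leq\alpha D+\frac\alpha8\,\omega^2b+C\Gamma\leq\alpha D+\frac\alpha4\frac b{t^2}+\frac\alpha4p^2b+C\Gamma .
\]
The term $\alpha D$ is absorbed by \eqref{Eineq}. The singular term $\alpha b/(4t^2)$ cancels with $\frac\alpha4\omega'b$. With \eqref{Gineq} we obtain
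\[
z'\leq CE+C\,b^{1-1/p}\big(p^2+p\,t^{1/p}c^2\big).
\]
Now use $b\leq Cz/p$ in the term with $p^2$, and $b\leq Ctz$ in the term with $c^2$. Since $E\leq Cz^{1-1/p}$ and $p^{1/p}\leq2$, we find
\[
z'\leq Cp\,(1+tc^2)\,z^{1-1/p}\qquad\text{a.e.\ in }(0,\tau).
\]
By Lemma \ref{lag} and \eqref{apriori}, $z(t)\to0$ as $t\to0$. We integrate the resulting inequality for $(z+\delta)^{1/p}$, let $\delta\to0$, and use \eqref{weight}. This gives
\[
E(t)+\frac{\alpha\,b(t)}{4t}\leq z(t)\leq\big(C_*\,\eta(\tau)^2\big)^p,\qquad0<t\leq\tau,
\]
with $C_*$ independent of $p$.

If $C_*\eta(\tau)^2<1$, letting $p\to\infty$ gives $E=b=0$. Hence $X_1=X_2$ on $[0,\tau]$. The flow determines the body, the density and the velocity, so the two solutions coincide on $[0,\tau]$. The continuation argument at the end of Section \ref{sreg} completes the proof. \qed

\section{Proof of Lemma \ref{reg}}\label{preg}

We freeze $(\cS,\rho,u)$ and consider the following linear problem for $v$:
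\begin{equation}\label{lin}
\int_0^T\!\!\int_\Omega\rho v\cdot(\partial_t\psi+u\cdot\nabla\psi)-(\bS(\nabla v)-P(\rho)I):\nabla\psi=-\int_\Omega\rho_0u_0\cdot\psi(0),\quad\psi\in\mathcal T .
\end{equation}
Solutions are sought with $\sqrt\rho\,v\in L^\infty L^2$ in the space
\[
\mathcal V=\{v\in L^2(0,T;H^1_0):\ v(t)\in V(t)\text{ for a.e.\ }t\}.
\]
The field $u$ is one such solution. Following the scheme of \cite{Bra,GS}, we show that there is only one, and we construct one with the required regularity. This section uses only Lemma \ref{ell}.

\subsection{Density of test functions}

Let $\mathcal W=\{\psi\in\mathcal V\cap H^1(0,T;L^2)\cap L^\infty(0,T;H^1):\psi(T)=0\}$. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $\bigcup_t\cS(t)$.

\begin{Lemma}\label{dens}
The space $\mathcal T$ is dense in $\mathcal V$. It is dense in $\mathcal W$ for the norm of $H^1L^2\cap L^4H^1$. Moreover $u$ is a limit in $\mathcal V$ of fields $\chi u_\cS+\psi$, where $\psi\in\mathcal T$ vanishes near the body.
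\end{Lemma}

\begin{proof}
Let $\psi\in\mathcal W$, and let $\psi_\cS(t)$ be the rigid field equal to $\psi(t)$ on $\cS(t)$. Locally in time the body contains a fixed disc, so the coefficients of $\psi_\cS$ belong to $H^1(0,T)$ and vanish at $T$. Smoothing them approximates $\chi\psi_\cS$ by elements of $\mathcal T$.

The remainder $\tilde\psi=\psi-\chi\psi_\cS$ vanishes on the body. The function $d(t,x)=\dist(x,\cS(t)\cup\partial\Omega)$ is Lipschitz in $(t,x)$. Hardy's inequality gives $\|\tilde\psi/d\|_{L^2(\cF(t))}\leq C\|\nabla\tilde\psi\|_2$, uniformly in $t$. Let $\kappa$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. In the fluid,
\[
|\tilde\psi|\,|\nabla_{t,x}\kappa(d/\delta)|\leq C\,\mathbf 1_{\{d<2\delta\}}|\tilde\psi|/d ,
\]
so $\kappa(d/\delta)\tilde\psi\to\tilde\psi$ in $H^1L^2\cap L^4H^1$. It remains to cut off near $T$, reflect across $t=0$ and mollify in $(t,x)$.

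The same construction works in $\mathcal V$. Applied to $u-\chi u_\cS$, it gives the last assertion.
\end{proof}

Interpolating between $L^\infty L^2$ and $L^2L^8$ shows that $\sqrt\rho\,u$ and $\sqrt\rho\,v$ belong to $L^3L^4$. Thus $\rho v\otimes u\in L^{3/2}L^2$, and \eqref{lin} holds for all $\psi\in\mathcal W$.

\subsection{A regularized problem}

Let $\rho^\varepsilon$ be the mollification of $\rho$ in space. By \eqref{mass} it is Lipschitz in $(t,x)$. By the commutator lemma \cite[Vol.~1, Lemma 2.3]{Lions},
\[
\partial_t\rho^\varepsilon+\div(\rho^\varepsilon u)=\div(\rho^\varepsilon u)-\div(\rho u)^\varepsilon\longrightarrow0\quad\text{in }L^2L^2 .
\]
Indeed, at each time this commutator is bounded in $L^2$ by $CM\|\nabla u\|_2$, and it tends to zero when $u$ is replaced by a smooth field.

For $\delta\in(0,1)$ we first choose $\varepsilon\leq\delta$ so that the commutator has norm at most $\delta$. Any smaller $\varepsilon$ will also do. We then choose $\beta=\chi u_\cS+\psi$ as in Lemma \ref{dens}, with
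\[
\|\beta-u\|_{L^2H^1}+\|\div(\rho^\varepsilon(\beta-u))\|_{L^2L^2}\leq\delta .
\]
Set $\sigma=\rho^\varepsilon+\delta$ and $e=\partial_t\sigma+\div(\sigma\beta)$, and write $\dot v=\partial_tv+\beta\cdot\nabla v$. With constants independent of $\delta$,
\begin{equation}\label{coef}
\delta\leq\sigma\leq M+1,\qquad\|e\|_{L^2L^2}\leq C\delta,\qquad\|\nabla\beta\|_{L^2L^2}+\|\dot\sigma\|_{L^2L^2}\leq C .
\end{equation}

\begin{Lemma}\label{app}
Let $\Pi=P(\sigma)$ or $\Pi=0$, let $g$ be a bounded field, and let $v_0\in V(0)$. There is $v\in\mathcal V\cap H^1L^2\cap L^\infty H^1$ such that $v(0)=v_0$ and, for a.e.\ $t$,
\begin{equation}\label{appeq}
\int_\Omega\sigma(\dot v-g)\cdot\psi+(\bS(\nabla v)-\Pi I):\nabla\psi=0,\qquad\psi\in V(t).
\end{equation}
With $C$ depending on $g$ but not on $\delta$,
\begin{equation}\label{est2}
\|\nabla v\|^2_{L^\infty L^2}+\|\sqrt\sigma\,\dot v\|_{L^2L^2}^2+\|\nabla v\|_{L^2L^4}^2\leq C(1+\|\nabla v_0\|_2^2).
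\end{equation}
If $g=0$, then, as $\delta\to0$,
\begin{equation}\label{est1}
\|\sqrt\sigma\,v(t)\|_2^2+\alpha\int_0^t\|\nabla v\|_2^2\leq(1+o(1))\big(\|\sqrt{\sigma(0)}\,v_0\|_2^2+Ct\big).
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Existence.} Let $Z$ be the flow of $\beta$. It equals $h+Qy$ on $\cS_0$, and $\nabla Z$ is Lipschitz in time. The formula $v(t,Z(t,y))=Q(t)\bar v(t,y)$ identifies $V(t)$ with $V(0)$. Under it, $\bar v'$ corresponds to $\dot v-rv^\perp$. Put
\[
\mathfrak a_t(\bar v,\bar\psi)=\int\bS(\nabla v):\nabla\psi\,dx,\qquad\mathfrak l_t(\bar\psi)=\int\Pi\div\psi\,dx .
\]
Then \eqref{appeq} reads
\[
\mathfrak a_t(\bar v,\bar\psi)-\mathfrak l_t(\bar\psi)=(f,\bar\psi)_{L^2},\qquad f=(\sigma\circ Z)\det\nabla Z\;(\bar g-\bar v'-r\bar v^\perp).
\]
The form $\mathfrak a_t$ is symmetric and coercive on $V(0)$. The coefficients of $\mathfrak a_t$ and $\mathfrak l_t$ are Lipschitz in $t$, uniformly in $y$. Define
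\[
\mathcal E(t)=\tfrac12\mathfrak a_t(\bar v,\bar v)-\mathfrak l_t(\bar v)+C_0,
\]
where $C_0$ is chosen so that $\mathcal E$ is comparable to $1+\|\nabla v\|_2^2$, uniformly in $\delta$.

Take Galerkin approximations in subspaces of $V(0)$ containing $v_0$, and test with $\bar v'$. This bounds them in $H^1L^2\cap L^\infty H^1$, with constants depending on $\delta$. A weak limit solves \eqref{appeq}, and by lower semicontinuity it satisfies $\mathcal E(t)\leq\mathcal E(0)+C_\delta t$.

\emph{Proof of \eqref{est2}.} Testing the equations at times $t$ and $s$ with $\bar v(t)-\bar v(s)$ gives
\begin{align*}
2\mathcal E(t)-2\mathcal E(s)={}&\big(f(t)+f(s),\bar v(t)-\bar v(s)\big)_{L^2}\\
&+(\mathfrak a_t-\mathfrak a_s)(\bar v(t),\bar v(s))-(\mathfrak l_t-\mathfrak l_s)(\bar v(t)+\bar v(s)).
\end{align*}
After division by $t-s$, the right side converges in $L^1$ as $t-s\to0$. So $\mathcal E\in W^{1,1}(0,T)$, and
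\[
\mathcal E'=(f,\bar v')_{L^2}+\tfrac12\mathfrak a_t'(\bar v,\bar v)-\mathfrak l_t'(\bar v).
\]
Now $\nabla v\circ Z=Q\nabla\bar v\,(\nabla Z)^{-1}$, $(\nabla Z)'=(\nabla\beta\circ Z)\nabla Z$, and $r$ is bounded. Hence, with $C$ independent of $\delta$,
\[
\mathcal E'\leq-\int\sigma(\dot v-g)\cdot(\dot v-rv^\perp)+C\int(1+|\nabla\beta|)(1+|\nabla v|^2)+C\int|\dot\sigma||\nabla v| .
\]
Lemma \ref{ell} with $q=4$ gives
\[
\|\nabla v\|_4^2\leq C\mathcal E+C\mathcal E^{1/2}\|\sqrt\sigma\,\dot v\|_2 .
\]
By Young's and Poincar\'e's inequalities,
\[
\mathcal E'+\tfrac14\|\sqrt\sigma\,\dot v\|_2^2\leq C\big(1+\|\nabla\beta\|_2^2+\|\dot\sigma\|_2^2\big)\mathcal E .
\]
Gr\"onwall's lemma and \eqref{coef} give \eqref{est2}.

\emph{Proof of \eqref{est1}.} Taking $\psi=v$ in \eqref{appeq}, we get
\[
\frac12\frac d{dt}\int\sigma|v|^2+\int\bS(\nabla v):\nabla v=\frac12\int e|v|^2+\int\Pi\div v .
\]
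By Ladyzhenskaya's inequality,
\[
\int|e||v|^2\leq C\|e\|_2\|v\|_2\|\nabla v\|_2\leq\frac\alpha2\|\nabla v\|_2^2+C\delta^{-1}\|e\|_2^2\,\|\sqrt\sigma\,v\|_2^2 .
\]
Since $\int_0^T\delta^{-1}\|e\|_2^2\leq C\delta$, Gr\"onwall's lemma gives \eqref{est1}.
\end{proof}

\subsection{Uniqueness for the linear problem}\label{linuni}

Let $w$ be the difference of two solutions of \eqref{lin}, and let $g\in C_c^\infty((0,T)\times\Omega)$. We take $\varepsilon$ so small that, in addition, $\|(\rho^\varepsilon-\rho)w\|_{L^2L^2}\leq\delta$.

Apply Lemma \ref{app} with time reversed and $\Pi=0$. It provides $\psi_\delta\in\mathcal W$, bounded as in \eqref{est2}, such that for a.e.\ $t$
\[
\int\sigma g\cdot w=-\int\sigma\dot\psi_\delta\cdot w+\int\bS(\nabla\psi_\delta):\nabla w .
\]
Using $\psi_\delta$ as a test function in the equation for $w$, we obtain
\[
\int_0^T\!\!\int\sigma g\cdot w=\int_0^T\!\!\int(\rho-\sigma)\,w\cdot\dot\psi_\delta+\int_0^T\!\!\int\rho w\cdot\big((u-\beta)\cdot\nabla\psi_\delta\big).
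\]
The right side is bounded by
\[
\delta^{-1/2}\|(\rho-\sigma)w\|_{L^2L^2}\|\sqrt\sigma\,\dot\psi_\delta\|_{L^2L^2}+\|\rho w\|_{L^\infty L^2}\|u-\beta\|_{L^2L^4}\|\nabla\psi_\delta\|_{L^2L^4}\leq C\delta^{1/2}.
\]
Letting $\delta\to0$ gives $\rho w=0$. The equation for $w$ then reduces to $\int_0^T\!\int\bS(\nabla w):\nabla\psi=0$. By Lemma \ref{dens} we may take $\psi=w$, and so $w=0$.

\subsection{Passage to the limit}

Choose $v_0^\delta\in V(0)$ such that $\sqrt{\sigma(0)}\,v_0^\delta\to\sqrt{\rho_0}\,u_0$ in $L^2$. This is possible by a diagonal argument, since smooth elements of $V(0)$ approximate $u_0$ in $L^2(\rho_0\,dy)$. If $u_0\in V(0)$, take $v_0^\delta=u_0$. Let $v^\delta$ be given by Lemma \ref{app} with $\Pi=P(\sigma)$ and $g=0$. It satisfies
\begin{equation}\label{cons}
\partial_t(\sigma v^\delta)+\div(\sigma v^\delta\otimes\beta)=\sigma\dot v^\delta+ev^\delta .
\end{equation}

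Along a subsequence, $\sigma\to\rho$ boundedly and a.e., $\sigma\beta\to\rho u$ in $L^2L^2$, and, by \eqref{est1}, $v^\delta\rightharpoonup v$ in $\mathcal V$. Also $ev^\delta\to0$ in $L^1$. By \eqref{appeq} and \eqref{cons}, $v$ solves \eqref{lin}. Hence $v=u$, and \eqref{est1} gives (iv).

Suppose that $u_0\in V(0)$. By \eqref{est2}, $\sqrt\sigma\,\dot v^\delta$ has a weak limit $\tilde a$ in $L^2L^2$. Set $a=\tilde a/\sqrt\rho$ where $\rho>0$, and $a=0$ elsewhere. Then $\sigma\dot v^\delta\rightharpoonup\rho a$. So \eqref{cons} gives (i), and \eqref{est2} gives (iii) for $s=0$.

Equation \eqref{appeq} gives (ii) integrated in time, for all $\psi\in\mathcal V$. Take $\psi=\kappa(t)Q\bar\psi\circ Z^{-1}$, with one fixed flow $Z$ and with $\bar\psi$ in a countable dense subset of $V(0)$. This yields (ii) for a.e.\ $t$.

For general $u_0$, we apply this to the restriction of the solution to $[s,T]$, since $u(s)\in V(s)$ for a.e.\ $s$. The constants are uniform in $s$, and by (i) the field $\rho a$ does not depend on $s$. \qed

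\section{The fluid alone}\label{alone}

In a bounded domain the proofs apply with $\cS=\emptyset$, $Q=I$ and $r=0$.

On $\T^2$ we also take $V(t)=H^1(\T^2)$, and $X(t,y)-y$ is periodic. The estimates in Lemma \ref{ell} are then those for periodic singular integrals, and Lemma \ref{dens} follows by mollification. Poincar\'e's inequality is replaced by
\[
\|v\|_2\leq C\big(\|\nabla v\|_2+\|\sqrt\sigma\,v\|_2\big),\qquad0\leq\sigma\leq M+1,\quad\int\sigma\geq\int\rho_0>0 .
\]
In the proof of \eqref{est1} this adds the term $C\delta^{-1/2}\|e\|_2\|\sqrt\sigma\,v\|_2^2$, whose coefficient tends to $0$ in $L^1(0,T)$. In the proofs of \eqref{Eineq} and \eqref{est2}, Poincar\'e's inequality was needed only for terms containing an angular velocity.

In Section \ref{linuni}, $\rho w=0$ and $\nabla w=0$ imply $w=0$. In Section \ref{puni}, $E=b=0$ gives $\rho_0\xi=0$ and $\nabla\xi=0$, hence $\xi=0$.

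\appendix
\section*{Appendix A. Proof of Theorem \ref{exi}}

We use two known results for a fluid on $\T^2$, under the assumptions of the theorem on $P$, $\mu$ and $\lambda$.
\begin{itemize}
\item (Desjardins \cite{Des}.) If $\rho_0\in L^\infty$ and $u_0\in H^1$, there are $T_0\in(0,\infty]$ and a solution which satisfies Definition \ref{def} for every $T<T_0$. If $T_0<\infty$, its density is unbounded on $(0,T_0)$.
\item (Lions \cite[Vol.~2, Chapter 5]{Lions}.) Consider a sequence of weak solutions with uniformly bounded density, energy and dissipation, whose initial densities and momenta converge in $L^2$. A subsequence converges weakly to a weak solution with the limit data.
\end{itemize}

\noindent\emph{Step 1: an identity.} The following computation goes back to \cite{Lions,Des}. Consider a weak solution with bounded density, and set
\[
\Phi=\Delta^{-1}\div(\rho u),\qquad\Phi_0=\Phi(0),\qquad\Xi=\Sigma-\rho u\otimes u,\qquad\mathcal R=\nabla^2\Delta^{-1}.
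\]
Since $\partial_t(\rho u)=\div\Xi$, we have $\partial_t\Phi=\mathcal R:\Xi$. With $\overline P$ the mean of $P(\rho)$, this reads
\[
\partial_t\Phi+u\cdot\nabla\Phi=\nu\div u-P+\overline P+\mathcal C,\qquad\mathcal C=\sum_{i,j}[u_j,\mathcal R_{ij}](\rho u_i).
\]
Here $\partial_t\Phi\in L^1L^2$ and $u,\nabla\Phi\in L^2L^4$. By mollification and \eqref{comp} we may integrate along the flow. Using \eqref{ode} and Lemma \ref{lag}, we get
\begin{equation}\label{logrho}
\nu\log\frac{\rho(t,X)}{\rho_0}=\Phi_0-\Phi(t,X)+\int_0^t(\overline P-P+\mathcal C)(s,X(s))\,ds .
\end{equation}
The bound on the kernel of $\mathcal R$ gives
\begin{equation}\label{kernel}
|\mathcal C(x)|\leq C\int\frac{|u(x)-u(x')|}{|x-x'|^2}\,|\rho u(x')|\,dx' .
\end{equation}

Suppose that $u_0\in H^1$. Lemmas \ref{reg}(iii) and \ref{ell} give $u\in L^\infty H^1\cap L^2W^{1,8}$. Then $\Phi$ is continuous in $(t,x)$, and $\mathcal C\in L^1L^\infty$. Applying \eqref{logrho} on successive intervals shows that $\|\log\rho(t)\|_\infty$ is finite and continuous in $t$.

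\medskip\noindent\emph{Step 2: an estimate at the energy level.} Assume now that $M^{-1}\leq\rho\leq M$ on $[0,\tau]$, with $\tau\leq1$. By Theorem \ref{ene}, the constants below depend only on $M$ and on a bound for $\|u_0\|_2$. Ladyzhenskaya's inequality gives $\|u\|_4^2+\|\Xi\|_2\leq CN$. It also gives $\|u-u(\cdot-x')\|_4\leq C|x'|^{1/2}N$, and therefore
\[
\|u\,e^{t\Delta}\rho-e^{t\Delta}(\rho u)\|_4\leq Ct^{1/4}N .
\]
Since $e^{t\Delta}\rho\geq M^{-1}$ and $\rho u(t)=\rho_0u_0+\div\int_0^t\Xi$, it follows that
\[
t^{-1/4}\|u(t)\|_4\leq C\Big(N(t)+t^{-1/4}\|e^{t\Delta}(\rho_0u_0)\|_{H^{1/2}}+\frac1t\int_0^tN\Big).
\]
The right side is bounded in $L^2(0,\tau)$, by Plancherel's theorem and Hardy's inequality.

Split \eqref{kernel} at $|x-x'|=\sqrt t$. Morrey's inequality and \eqref{grad} give
\[
\|\mathcal C\|_\infty\leq C\big(t^{1/8}\|\nabla u\|_8+t^{-1/12}\|\nabla u\|_3\big)\|u\|_4\leq C\,(t^{1/2}c)\,(t^{-1/4}\|u\|_4).
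\]
By \eqref{weight}, $\int_0^t\|\mathcal C\|_\infty\leq C\eta(t)$. Moreover
\begin{align*}
\|\Phi(t)-e^{t\Delta}\Phi_0\|_\infty&\leq\|(1-e^{t\Delta})\Phi(t)\|_\infty+\Big\|e^{t\Delta}\int_0^t\mathcal R:\Xi\Big\|_\infty\\
&\leq Ct^{1/4}\|u(t)\|_4+Ct^{-1/2}\int_0^tN\leq C\eta(t)^{1/2}.
\end{align*}
If $\eta(\tau)$ is small enough for Lemma \ref{flow}, then \eqref{logrho} yields, for a.e.\ $t\leq\tau$,
\begin{equation}\label{key}
\Big\|\nu\log\frac{\rho(t,X)}{\rho_0}-\Phi_0\Big\|_\infty\leq\|e^{t\Delta}\Phi_0\|_\infty+C\eta(t)^{1/2}.
\end{equation}
The right side is finite for $t>0$. Hence $\Phi_0\in L^\infty$, and the condition is necessary.

\medskip\noindent\emph{Step 3: sufficiency.} Assume that $\Phi_0\in L^\infty$. Let $\rho_0^n$ and $\rho_0^nu_0^n$ be mollifications of $\rho_0$ and $\rho_0u_0$. Then $u_0^n$ is smooth, $u_0^n\to u_0$ in $L^2$, and $\|\Phi_0^n\|_\infty\leq\|\Phi_0\|_\infty$. Let $(\rho^n,u^n)$ be the corresponding solutions of Desjardins. Define $M$ by
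\[
\log M=\|\log\rho_0\|_\infty+(2\|\Phi_0\|_\infty+2)/\nu .
\]
Let $T_n\leq1$ be the largest time up to which $\|\log\rho^n\|_\infty\leq\log M$. By Step 1, $T_n>0$, and either $T_n=1$ or equality holds at $T_n$.

For a smooth field $\psi(x)$ we have
\[
\frac12\int\rho^n|u^n|^2\geq\int\rho^n\Big(u^n\cdot\psi-\frac12|\psi|^2\Big).
\]
On $[0,T_n]$ the derivative of the right side is bounded by $C_\psi N_n$, by \eqref{mass} and \eqref{mom}. At $t=0$ the two sides differ by $\frac12\int\rho_0^n|u_0^n-\psi|^2$. The kinetic energy balance in the proof of Theorem \ref{ene} therefore gives
\[
\eta_n(t)^2\leq C\|u_0^n-\psi\|_2^2+C_\psi\,t^{1/2},\qquad t\leq T_n .
\]

Choose $\psi$ close to $u_0$ in $L^2$, and then $T\in(0,1)$ small. For large $n$, estimate \eqref{key} then applies on $[0,\min(T,T_n)]$ with $C\eta_n^{1/2}\leq1$. It gives $\|\log\rho^n\|_\infty\leq\log M-1/\nu$ on this interval, so $T_n>T$. Lions' compactness theorem now provides a weak solution on $[0,T]$ with $M^{-1}\leq\rho\leq M$. \qed

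\end{document}
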